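\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\def\ZZ{{\bf Z}}
\def\CC{{\bf C}}
\def\QQ{{\bf Q}}
\def\PP{{\bf P}}
\def\FF{{\bf F}}
\def\cO{{\cal O}}
\def\cF{{\cal F}}
\def\cH{{\cal H}}
\def\cJ{{\cal J}}
\def\Gr{{\rm Gr}}
\def\Hom{{\rm Hom}}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{rem}[theo]{Remark}
\newtheorem{exam}[theo]{Example}

\title{\bf Homology fiber bundles of surfaces of general type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a projective degeneration of surfaces of general type, with smooth total space and constant integral homology, has no singular fibers. This proves the smoothness conjecture of Fern\'andez de Bobadilla and Koll\'ar for surfaces of general type.
\end{abstract}

\section{\bf Introduction.}

Let $f: X \rightarrow \Delta$ be a projective morphism from a complex manifold onto a disk, smooth outside the special fiber $X_0$. The homology of a nearby fiber $X_t$ differs from that of $X_0$ by the vanishing cycles, which are assembled from the Milnor fibers of $f$ at the singular points of $X_0$. One calls $f$ a {\it homology fiber bundle} if $H_*(X_t,\ZZ) \rightarrow H_*(X,\ZZ)=H_*(X_0,\ZZ)$ is an isomorphism. An isolated singular point is incompatible with this condition (cf. \cite{milnor}). In particular a homology fiber bundle of curves is smooth.

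For non-isolated singularities the situation is different. No Milnor fiber at a singular point is acyclic (cf. \cite{acampo1}), but the local contributions may cancel along the singular locus. Fern\'andez de Bobadilla and Koll\'ar conjectured in \cite{BK} that $f$ is nevertheless smooth if $X_t \subset X$ is a homotopy equivalence. The problem is related to a question of Koll\'ar and Pardon on universal covers \cite{KP} and to the study of one-forms without zeros, carried out for threefolds in \cite{HS}. Singular homology fiber bundles were found by Corr\^ea and Koll\'ar \cite{CK}, and the conjecture in its general form was recently disproved by Corr\^ea, Koll\'ar, Schreieder and Wang \cite{CKSW}. This leaves the problem of deciding which varieties can acquire singularities not seen by topology.

Here we solve it for surfaces of general type, a case which to our knowledge was open. We prove that {\it a homology fiber bundle whose general fiber is a surface of general type is smooth} (theorem \ref{main}). Nothing is assumed about the singularities of $X_0$, the minimality of the fibers or their numerical invariants. The corresponding statement is false in Kodaira dimensions $0$ and $1$ (example \ref{elliptic}).

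The proof has two parts, according to the log canonical threshold $\alpha$ of $X_0$. If $\alpha<1$ we study the eigenvalue $\exp(-2\pi i\alpha)$ of the local monodromies. We show that, on a minimal model, its contributions can cancel only if $X_0$ contains a curve of canonical degree zero which is elliptic or is a cycle of rational curves (theorem \ref{nonlc}). This uses the relation between multiplier ideals and vanishing cycles due to Budur and Saito \cite{BS}; the resulting weight filtrations were studied in \cite{olano} and \cite{SY}. If $\alpha=1$ then $X_0$ must have normal crossings. Cancellation is then possible on the level of topology, as the dunce hat surfaces of \cite{rollenske} and \cite{soukhanov} suggest, and we rule it out using projectivity (theorem \ref{lc}).

\section{\bf Preliminaries.}

\paragraph{2.1.}
From now on $\dim X=3$, the fibers of $f$ are connected and $f$ is a homology fiber bundle. We write $K=K_X$, $\Sigma={\rm Sing}\, X_0$, $F_x$ for the Milnor fiber at $x$ and $T$ for its monodromy. The hypothesis means that the complex of vanishing cycles has zero hypercohomology on $X_0$, over $\ZZ$ and hence over any field. The class of $X_t$ in $H_4(X_0,\ZZ)$ is the sum of the components of $X_0$ with their multiplicities, and it generates this group. Therefore $X_0$ is irreducible and reduced, and $\dim \Sigma \le 1$.

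\paragraph{2.2.}
We can assume that $f$ is the restriction of a projective morphism from a smooth algebraic threefold to a smooth curve. Indeed, map $\Delta$ to a Hilbert scheme, resolve the Zariski closure of the image and lift the map to this resolution $Q$. Replace the lift by an algebraic arc which has the same $1$-jet and does not lie in the discriminant. The special fiber and its first infinitesimal neighborhood do not change, so the total space remains smooth. The complement to the discriminant in a small ball of $Q$ is connected. Hence the deformation type of $X_t$ and the specialization map do not change either.

If $X_t$ is of general type then, in proving that $f$ is smooth, we can also assume that $K$ is $f$-nef. Otherwise there is an extremal contraction $q: X \rightarrow \bar X$ over the base. It is birational since $X_t$ is not uniruled, and its exceptional divisor is horizontal since the fibers are irreducible. By \cite{mori}, $\bar X$ is smooth and $q$ is the blow up of a smooth horizontal curve $\Gamma$. From $Rq_*\ZZ=\ZZ_{\bar X} \oplus \ZZ_{\Gamma}[-2]$ we see that $\bar X$ is a homology fiber bundle and that $\Gamma$ is unramified over $0$. So $f$ is smooth if $\bar X \rightarrow \Delta$ is, and one proceeds by induction.

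\paragraph{2.3.}
Let $\alpha$ be the log canonical threshold of $(X,X_0)$. In 2.3--2.5 we suppose that $\alpha<1$. Let $Z \subset \Sigma$ be the non-klt locus of $(X,\alpha X_0)$ with its reduced structure. We choose a $\QQ$-factorial dlt modification
$$\mu: X' \rightarrow X, \qquad K_{X'}+E+\alpha X_0'=\mu^*(K+\alpha X_0),$$
where $X_0'$ is the strict transform and $E$ is the reduced exceptional divisor; $\mu(E)=Z$. The components of the intersections of components of $E$ are the {\it strata}, and an $i$-stratum is one of dimension $i$. Each stratum is normal and is a dlt pair with respect to the different. When working near a point $x \in Z$ we pass to a small \'etale or analytic neighborhood, so that all strata have connected fibers over $x$. We need two facts (\cite{kollar}, 4.37 and 4.40).

\smallskip
(i) A $2$-stratum is either compact or is fibered over a branch of $Z$ at $x$. In the first case the union of the $1$-strata contained in it has at most two connected components. In the second case this union is connected or empty, provided that all these $1$-strata are compact.

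(ii) If there is a $0$-stratum over $x$, then every stratum contains one. Any two $0$-strata are joined by a chain of {\it links}, i.e. of $1$-strata isomorphic to $\PP^1$ on which the different is the sum of two $0$-strata.

\smallskip
The pair $(X',E+X_0')$ has normal crossings along a link $\Gamma \subset E_1 \cap E_2$. At the $0$-strata this is part of the definition of dlt. At any other $y \in \Gamma$ the different vanishes. Hence $E_1$ is smooth at $y$, no third boundary component contains $y$, and $X'$ is smooth along $E_1-y$ near $y$. In the local index one cover of $E_1$ the preimage of $E_1$ is a normal germ, unramified over the simply connected $E_1-y$. So the cover is trivial, $E_1$ is Cartier and $X'$ is smooth at $y$. The surface $E_2$ is smooth for the same reason, and it cuts out on $E_1$ the reduced smooth curve $\Gamma$.

We fix a log resolution $\tilde X \rightarrow X'$ which is an isomorphism over the normal crossing locus, and write $\sum N_iD_i$ for the divisor of $f$ on $\tilde X$. The divisors $D_i$ with log discrepancy zero are the strict transforms of the components of $E$, and they have the same strata as $E$.

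\paragraph{2.4.}
Put $\lambda=\exp(-2\pi i \alpha)$. Let $M$ be the generalized $\lambda$-eigenspace of the vanishing cycles, regarded as a perverse sheaf on $\Sigma$. Thus
$$\cH^i(M)_x=H^{i+2}(F_x,\CC)_{\lambda}, \qquad H^*(X_0,M)=0 .$$
It is a summand of a complexified mixed Hodge module, and we recall its properties from \cite{saito1}, \cite{saito2} (cf. also \cite{steenbrink}, \cite{zucker}).

\smallskip
(a) The weight filtration $W$ is the monodromy filtration, centered at $2$, of the logarithm $N$ of the unipotent part of $T$. Each $\Gr_k=\Gr^W_kM$ is a direct sum of skyscrapers, which are Hodge structures of weight $k$, and of intersection complexes on curves. The latter come from the variations $\Gr^W_{k-1}H^1(F_x)_{\lambda}$, whose Hodge types $(p,q)$ have $p,q \in \{0,1\}$. A Hermitian pairing identifies $M$ with its conjugate dual, and $\Gr_k$ with the conjugate dual of $\Gr_{4-k}$. On a skyscraper summand of $\Gr_2$ it gives a non-degenerate form for which the Hodge decomposition is orthogonal. The stalks $\cH^i(W_kM)_x$ have weights at most $k+i$.

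\smallskip
(b) The extreme step of the Hodge filtration is an exact functor $S$ to coherent sheaves, defined on all the modules which occur below, with $H^i(X_0,S(M'))=F^2H^i(X_0,M')$. For a skyscraper $H$ it gives $F^2H$. Let $C$ be a curve with normalization $\nu: \tilde C \rightarrow C$, let $j$ be the inclusion of a Zariski open subset of $\tilde C$, and let $V$ be a polarized variation on this subset with $F^2V=0$ and ${\rm rk}\, F^1V=1$. Then $S(IC(V))=\nu_*L$, where $L$ is a line bundle with
\begin{equation} \label{semipositive}
\deg L \ge 2g(\tilde C)-2 .
\end{equation}
The quotient $Rj_*V[1]/j_*V[1]$ is a sum of skyscrapers $H_y$ with $\dim F^2H_y \le 1$. One has $S(\nu_*Rj_*V[1])=\nu_*L^+$, where $L^+$ is a line bundle and $L^+/L=\oplus F^2H_y$.

\smallskip
(c) By \cite{BS}, in terms of multiplier ideals,
$$\cF:=S(M)=\omega_X \otimes \cJ((\alpha-\epsilon)X_0)/\cJ(\alpha X_0)=\omega_X \otimes \cO_Z .$$
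Put $W_k\cF=S(W_kM)$, and for $x \in Z$ let $w(x)$ be the least $k$ such that $W_k\cF_x=\cF_x$. Then {\it $w(x)-1$ is the largest number of components of $E$ through a point over $x$}. Indeed, $\cF$ and $W_k\cF$ are the direct images of the corresponding sheaves on $\tilde X$. There $W_k$ is generated by the forms $\omega$ for which $f^{-\alpha}\omega$ has at most $k-1$ logarithmic poles. The pull back of a volume form of $X$ is a unit times a monomial, and its logarithmic poles are the components of $E$.

\paragraph{2.5.}
We shall use A'Campo's model of the Milnor fiber (cf. \cite{acampo2}). In it $F_x$ maps to the part of $\bigcup D_i$ lying over a ball about $x$. The fiber over a point which lies exactly on $D_1,\dots,D_r$ is
$$\{u \in (S^1)^r \ \vert \ u_1^{N_1}\cdots u_r^{N_r}=1\}.$$
This is a union of $\gcd(N_1,\dots,N_r)$ tori, and $T$ permutes them cyclically by a translation. Note that $\lambda^{N_i}=1$ if and only if the log discrepancy of $D_i$ with respect to $(X,\alpha X_0)$ is an integer.

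\section{\bf Special fibers which are not log canonical.}

We call a component $C$ of $Z$ of dimension one a {\it curve of weight $k$} if $w(x)=k$ at its general point; $k$ is $2$ or $3$. Since $\cF$ has rank one on $C$, the space $F^1H^1(F_x)_{\lambda}$ is a line for general $x \in C$. On the other components of $\Sigma$ it is zero. The part of weight two in $H^1(F_x)_{\lambda}$ has type $(1,1)$. Hence it has rank one on the curves of weight $3$, and vanishes on all other components of $\Sigma$.

For $C$ of weight $k$ let $V_C=\Gr^W_{k-1}H^1(F_x)_{\lambda}$. This variation is a quotient of $H^1(F_x)_{\lambda}$. Let $L_C$ be the line bundle attached to it in 2.4(b). We say that $C$ is {\it constant} if $H^1(L_C) \ne 0$. As $H^1(L_C)=F^2H^2(\tilde C,j_*V_C)$, this means that $F^1V_C$ is a constant summand of $V_C$. In this case $L_C=\omega_{\tilde C}$.

\begin{theo} \label{nonlc}
Let $f$ be a homology fiber bundle of surfaces such that $K$ is $f$-nef and $\alpha<1$. Then $Z$ contains a reduced curve $G$ with $K \cdot G=0$ and $H^1(G,\cO_G) \ne 0$.
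\end{theo}

The plan is to compute the Euler characteristic of $M$ separately in four Hodge types. Only constant curves contribute to it negatively. On the other hand, a rational constant curve $C$ passes $K\cdot C+2$ times through points which contribute positively. The following lemmas make this precise.

\begin{lemm} \label{marked}
Let $C$ be a constant curve of weight $k$. Then $\tilde C$ contains $K \cdot C+2-2g(\tilde C)$ distinct points, to be called marked, with the following properties. If $y$ is marked and $x=\nu(y)$, then $w(x)=k+1$ and $\Gr_{k+1}$ has at $x$ a skyscraper summand with non-zero part of type $(2,k-1)$. Moreover, the extension of this summand by the part of $\Gr_k$ supported on the branch $y$ is non-trivial.
\end{lemm}

\noindent {\bf Proof.} The projection to $V_C$ gives by adjunction a morphism $M \rightarrow \nu_*Rj_*V_C[1]$, whose image contains $IC(V_C)$. Applying $S$ we get $L_C \subset \nu^*\omega_X \subset L_C^+$. We mark the points at which the first inclusion is strict. At each of them the quotient has length one, which gives their number.

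If $y$ is marked, the morphism $M \rightarrow H_y$ induces a surjection of the cyclic module $\cF_x$ onto the line $F^2H_y$. Since $F^1V_C$ is a constant summand of type $(1,k-2)$, this line is a summand of $H_y$ of type $(2,k-1)$. By strictness $W_k\cF_x$ maps to zero and $W_{k+1}\cF_x$ maps onto it. So $w(x)=k+1$, and the line is in the image of the skyscraper summand of $\Gr_{k+1}$ at $x$. The last assertion holds because $Rj_*V_C[1]$ has no subobject supported at $y$. \hfill $\Box$

\begin{lemm} \label{two}
If $x$ is the image of a marked point of a constant curve of weight $2$, then $Z$ has at most two branches at $x$.
\end{lemm}

\noindent {\bf Proof.} We have $w(x)=3$, so there is no $0$-stratum over $x$. The module $\Gr^W_3\cF_x$ is cyclic, hence indecomposable, and it has a skyscraper summand. Therefore no curve of weight $3$ passes through $x$, and all $1$-strata near $\mu^{-1}(x)$ are compact and pairwise disjoint. Consider the connected graph whose vertices are the $2$-strata and whose edges are the $1$-strata. By 2.3(i) all valencies are at most two, and a non-compact $2$-stratum has valency at most one. So there are at most two non-compact $2$-strata. Each branch of $Z$ is the image of one of them. \hfill $\Box$

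\bigskip
Next let $b$ be a branch at $x$ of a curve of weight $3$, and let $x' \in b$ be a nearby point. The fiber $\mu^{-1}(x')$ is a tree of rational curves with at least one node. Pick an extreme component of this tree and the node lying on it. The circles of 2.5 over this node define a linear form $\delta_b$ on $H^1(F_{x'})_{\lambda}$, unique up to a factor. It vanishes on $W_1$, as does any vanishing cycle of a node. It is not zero: both divisors through the node have log discrepancy zero, so the period over such a circle of the Gelfand--Leray form of a transversal section is asymptotic to $ct^{\alpha-1}$ with $c \ne 0$. Thus $\delta_b$ is a coordinate on the line $\Gr^W_2H^1(F_{x'})_{\lambda}$. Using $F_{x'} \subset F_x$ we also view it as a form on $H^1(F_x)_{\lambda}$.

\begin{lemm} \label{cycles}
If $w(x)=4$, the forms $\delta_b$ on $H^1(F_x)_{\lambda}$ span a space of dimension at most one.
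\end{lemm}

\noindent {\bf Proof.} Over a $0$-stratum $z \in \mu^{-1}(x)$ the Milnor fiber $F_x$ contains a union of two-dimensional tori. The part of their first homology which pairs with the eigenvalue $\lambda$ has dimension two. Let $U_z$ be its image in the dual of $H^1(F_x)_{\lambda}$. By 2.3, a link meets the other divisors $D_i$ only at its two $0$-strata $z,z'$. The part of $F_x$ over the remaining $\CC^*$ is homotopy equivalent to the union of tori at either end, so $U_z=U_{z'}$. By 2.3(ii) the space $U=U_z$ does not depend on $z$. The node defining $\delta_b$ lies on a non-compact $1$-stratum $\Gamma$, which contains a $0$-stratum. Moving the circle along $\Gamma$ we see that $\delta_b \in U$.

It remains to show that $\dim U \le 1$ if there is at least one branch $b$. Let $E_1$ be the $2$-stratum containing the chosen extreme component. Then $\Gamma$ is the only non-compact $1$-stratum in $E_1$, and it has one point over $x$. Each $0$-stratum of $E_1$ lies on exactly two $1$-strata of $E_1$. A compact $1$-stratum containing a $0$-stratum is rational and its different has degree two, so it contains at most two $0$-strata. Hence the chain of $1$-strata of $E_1$ starting with $\Gamma$ ends with a compact curve $\Gamma'$ which contains exactly one $0$-stratum $z$.

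The different on $\Gamma'$ must then have a coefficient strictly between $0$ and $1$. On $\tilde X$ this means that $\Gamma'$ meets a divisor $D_l$ with $\lambda^{N_l} \ne 1$. Let $c$ be one of the circles over a general point of $\Gamma'$. Carrying it around $\Gamma' \cap D_l$ we obtain $T^{N_l}[c]=[c]$. So $[c]$ vanishes on $H^1(F_x)_{\lambda}$. But $c$ has a non-zero component in the two-dimensional space attached to $z$. Hence $\dim U_z \le 1$. \hfill $\Box$

\bigskip
Let $s_x$ be the dimension of the $(1,1)$ part of the skyscraper summand of $\Gr_2$ at $x$.

\begin{lemm} \label{orth}
If $r$ marked points of constant curves of weight $3$ lie over $x$, then $s_x \ge r$.
\end{lemm}

\noindent {\bf Proof.} We may suppose $r \ge 1$, so that $w(x)=4$. We work in a ball about $x$. Let $b_1,\dots,b_r$ be the corresponding branches and $A_i=\CC_{b_i}[1]$. The parts of $\Gr_3$ and $\Gr_1$ with strict support $b_i$ are $A_i$ and $NA_i \cong A_i$. Let $H$ be the skyscraper summand of $\Gr_2$, and let $\epsilon_k: \Gr_k \rightarrow \Gr_{k-1}[1]$ be the extension classes of the weight filtration. They satisfy
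$$\epsilon_2\epsilon_3=0, \qquad \epsilon_2N=N\epsilon_4,$$
and $\epsilon_2$ is adjoint to $\epsilon_3$ up to sign.

The component of $\epsilon_3$ in $\Hom(A_i,H[1])=H$ is a vector $u_i$. It is the image of the generator of $\cH^{-1}(A_i)_x$ under the connecting map $\cH^{-1}(\Gr_3)_x \rightarrow \cH^0(\Gr_2)_x=H$. This map is a morphism of Hodge structures, so $u_i \in H^{1,1}$. By duality the component of $\epsilon_2$ in $\Hom(H,NA_i[1])=H^*$ is a non-zero multiple of $\langle \,\cdot\,,u_i\rangle$. The vectors $u_i$ have three properties.

First, $u_i \ne 0$. Indeed the component of $\epsilon_4$ with values in $A_i[1]$ is non-zero by lemma \ref{marked}, and $\epsilon_2N=N\epsilon_4$.

Secondly, $\langle u_i,u_l\rangle=0$ for $i \ne l$. There are no extensions between intersection complexes on different branches, since their stalks at $x$ are in degree $-1$ and their costalks are in degree $1$. So only the summand $H$ of $\Gr_2$ contributes to the component of $\epsilon_2\epsilon_3$ in
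$$\Hom(A_i,NA_l[2])=H^2_{\{x\}}(b_l,\CC)=\CC .$$
This group is generated by the composition $A_i \rightarrow \CC_x[1] \rightarrow NA_l[2]$. Hence the component in question, which vanishes, is a non-zero multiple of $\langle u_i,u_l\rangle$.

Thirdly, the space of relations $\sum a_iu_i=0$ has dimension at most one. This space is a pure Hodge substructure of weight two in $\cH^{-1}(\Gr_3)_x$. Its image in $\cH^0(W_2M)_x$ comes from $\cH^0(W_1M)_x$, which has weights at most one, and so is zero. Therefore each relation lifts to a class in $\cH^{-1}(M)_x=H^1(F_x)_{\lambda}$ on which $\delta_{b_i}$, suitably normalized, takes the value $a_i$. Lemma \ref{cycles} gives the bound.

If the $u_i$ are independent we are done. Otherwise their span has dimension $r-1$ and there is a relation with, say, $a_1 \ne 0$. Pairing it with $u_1$ gives $\langle u_1,u_1\rangle=0$. So the span has a non-zero radical and is a proper subspace of the non-degenerate space $H^{1,1}$. \hfill $\Box$

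\bigskip
\noindent {\bf Proof of theorem \ref{nonlc}.} Let $n_k$ be the number of constant curves of weight $k$. Let $p_{q}$ be the total dimension of the parts of type $(2,q)$ in the skyscraper summands of $\Gr^WM$. Since $H^*(X_0,M)=0$, the Euler characteristic of $H^*(X_0,\Gr^WM)$ vanishes in each Hodge type. An intersection complex $IC(V)$ in $\Gr_k$ contributes
$$-H^0(\tilde C,j_*V)+H^1(\tilde C,j_*V)-H^2(\tilde C,j_*V),$$
the three terms being pure of weights $k-1$, $k$, $k+1$. The types $(2,0)$, $(2,1)$ and $(2,2)$ give
\begin{equation} \label{types}
p_0+\sum_{{\rm weight}\, 2} h^0(L_C)=0, \qquad
p_1+\sum_{{\rm weight}\, 3} h^0(L_C)=n_2, \qquad p_2=n_3 .
\end{equation}
In type $(1,1)$ the negative terms are $H^0$ for $k=3$ and $H^2$ for $k=1$. Each has total dimension $n_3$, so
\begin{equation} \label{middle}
\sum_x s_x \le 2n_3 .
\end{equation}

Suppose that $n_2>0$. By the first equation in (\ref{types}) the constant curves of weight $2$ are rational. By lemma \ref{marked} and the second equation, their marked points have at most $n_2$ images in $X$. Summing over these curves and using lemma \ref{two} we get
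$$\sum (K \cdot C+2) \le 2n_2 .$$
As $K$ is nef, each of them has $K \cdot C=0$ and two marked points. They are thus the edges of a graph with $n_2$ edges and at most $n_2$ vertices. Such a graph has a cycle, and the union of the curves in a cycle can be taken as $G$.

Suppose that $n_2=0$ and $n_3>0$. By (\ref{types}) the constant curves of weight $3$ are rational and their marked points have at most $n_3$ images. Lemma \ref{orth} and (\ref{middle}) give $\sum (K \cdot C+2) \le 2n_3$, and we find a cycle $G$ in the same way.

Finally let $n_2=n_3=0$. Then $\Gr^W\cF$ has no skyscraper summands, and $h^0(L_C)=h^1(L_C)=0$ for all $C$. Take a curve $C$ of the largest weight which occurs. The sheaf $\nu_*L_C$ is a quotient of $\cF$, so $L_C=\nu^*\omega_X$ and $K \cdot C=g(\tilde C)-1$. Since $K$ is nef, (\ref{semipositive}) yields $g(\tilde C)=1$ and $K \cdot C=0$. We take $G=C$. \hfill $\Box$

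\section{\bf Log canonical special fibers.}

\begin{theo} \label{lc}
Let $f$ be a homology fiber bundle of surfaces such that $K$ is $f$-nef and $(X,X_0)$ is log canonical. Then $f$ is smooth.
\end{theo}

\noindent {\bf Proof.} Suppose that $\Sigma \ne \emptyset$. We show first that $X_0$ has normal crossings. There are no isolated singular points, and at a general point of $\Sigma$ the equation of $X_0$ is $xy=0$. So the part of the vanishing cycles with eigenvalues different from $1$ has finite support. Having no hypercohomology, it is zero. Therefore, at each point of $\Sigma$, the Euler characteristic of the Milnor fiber equals the Lefschetz number of $T$, which vanishes by \cite{acampo1}. The non-isolated semi log canonical surface singularities in $\CC^3$, other than $xy$ and $xyz$, are (cf. \cite{LR})
$$x^2+y^2z, \qquad xyz+x^p \ \ (p \ge 2), \qquad xyz+x^p+y^q \ \ (1/p+1/q<1).$$
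These polynomials are weighted homogeneous, and their Milnor fibers have Euler characteristics $2$, $p$ and $p+q$. So none of them occurs.

Let $\tilde \Sigma$ be the normalization of $\Sigma$, let $P$ be the set of triple points, and let $\cH^i$ be the cohomology sheaves of the vanishing cycles with coefficients in $\FF_2$. Only $\cH^1$ and $\cH^2$ can be non-zero, and $\cH^2$ is supported on $P$. The hypercohomology spectral sequence gives $H^0(\Sigma,\cH^1)=H^1(\Sigma,\cH^1)=0$. At a triple point the Milnor fiber is a torus. The vanishing circles of the three adjacent double curves generate its first homology, and their sum is zero. Hence there is an exact sequence
$$0 \rightarrow \cH^1 \rightarrow \nu_*(\FF_2)_{\tilde \Sigma} \rightarrow (\FF_2)_P \rightarrow 0 .$$
It follows that all components of $\Sigma$ are rational and that the incidence map $H^0(\tilde \Sigma,\FF_2) \rightarrow \FF_2^P$ is bijective. In particular the number $n \ge 1$ of components equals the number of triple points. For a component $C$ let $m_C$ be the number of points of $\tilde C$ over $P$. Then $\sum m_C=3n$. The transpose of the incidence map sends $(1,\dots,1)$ to $(m_C)$, so {\it at least one $m_C$ is odd}.

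Let $\rho: Y \rightarrow X_0$ be the normalization. It is a smooth irreducible projective surface, and $L=\rho^*K=K_Y+R$, where $R=\rho^{-1}(\Sigma)$ is a nodal curve. Since $\tilde C$ is simply connected, $R$ has two components $C^+,C^-$ over each $C$. Adjunction on $Y$ gives $K \cdot C=L \cdot C^{\pm}=m_C-2$. The normal bundle of the immersion $\tilde C \rightarrow X$ is the sum of the normal bundles of its two immersions in $Y$. Comparing degrees we obtain
\begin{equation} \label{triple}
K_Y \cdot (C^++C^-)=K \cdot C-2=m_C-4 .
\end{equation}
Summation over $C$ yields
$$L \cdot R=2n, \qquad K_Y \cdot R=-n, \qquad R^2=3n .$$
By the Hodge index theorem $L^2 \le 4n/3$, and so
\begin{equation} \label{negative}
L \cdot K_Y=L^2-2n<0 .
\end{equation}
As $L$ is nef, $Y$ has Kodaira dimension $-\infty$. The Albanese map contracts the components of $R$, while $R^2>0$. Hence $Y$ is rational, $\chi(\cO_Y)=1$ and ${\rm Pic}\, Y=H^2(Y,\ZZ)$.

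The cohomology rings of $X_0$ and $X_t$ are isomorphic, compatibly with the fundamental classes. So $\Lambda=\rho^*H^2(X_0,\ZZ)$ is a unimodular lattice and $H^2(Y,\ZZ)=\Lambda \oplus \Lambda^{\perp}$. Let $e$ be the component of $K_Y$ in $\Lambda^{\perp}$. Take $C$ with $m_C$ odd. The class $C^+-C^-$ belongs to $\Lambda^{\perp}$, and by (\ref{triple}) its product with $K_Y$ is odd. Therefore $e \ne 0$.

Now $e \cdot (e-K_Y)=0$, so $\chi(\cO_Y(e))=1$ by Riemann--Roch. Since $L \in \Lambda$, (\ref{negative}) gives $L \cdot (K_Y-e)<0$ and thus $H^2(Y,\cO_Y(e))=0$. Consequently $e$ is the class of a non-zero effective divisor. But $X_0$ is projective and $\rho$ is finite, so $\Lambda$ contains an ample class, and $e$ is orthogonal to it. This is a contradiction. \hfill $\Box$

\section{\bf Surfaces of general type.}

\begin{theo} \label{main}
Let $f: X \rightarrow \Delta$ be a projective morphism from a smooth threefold, whose fibers $X_t$, $t \ne 0$, are smooth connected surfaces of general type. If $H_*(X_t,\ZZ) \rightarrow H_*(X,\ZZ)$ is an isomorphism, in particular if $X_t \subset X$ is a homotopy equivalence, then $f$ is smooth.
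\end{theo}

\noindent {\bf Proof.} By 2.2 we can assume that $f$ is algebraic and $K$ is $f$-nef. In view of theorem \ref{lc} it suffices to exclude the curve $G$ of theorem \ref{nonlc}. By the base point free theorem, a multiple of $K$ defines a birational morphism $h$ from $X$ to its relative canonical model. This model has rational singularities, so $R^1h_*\cO_X=0$ (cf. \cite{KM}). The fibers of $f$ are irreducible and $K^2>0$ on them. Hence the fibers of $h$ have dimension at most one, and $R^2h_*$ vanishes on the ideal sheaf of $G$. It follows that $R^1h_*\cO_G=0$. Since $h$ contracts $G$, this contradicts $H^1(G,\cO_G) \ne 0$. \hfill $\Box$

\begin{coro} \label{cover}
Let $f: X \rightarrow B$ be a morphism from a smooth projective threefold onto a smooth curve of positive genus, whose general fiber is a connected surface of general type. Let $\tilde B$ be the universal cover of $B$. Then $H_*(X \times_B \tilde B,\ZZ)$ is finitely generated if and only if $f$ is smooth.
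\end{coro}

\noindent {\bf Proof.} Since $\tilde B$ is homeomorphic to a plane, the homology of $X \times_B \tilde B$ relative to a smooth fiber is the direct sum, over the critical values in $\tilde B$, of the groups $H_*(f^{-1}(\Delta),X_t;\ZZ)$. Each critical value in $B$ occurs infinitely many times. So the sum is finitely generated exactly when all these groups vanish, and theorem \ref{main} applies. \hfill $\Box$

\medskip
For an elliptic curve $B$ this should be compared with the results of \cite{HS}.

\section{\bf Remarks and Examples.}

\begin{exam} \label{elliptic} {\rm The following construction, of the kind used in \cite{CK}, shows that the curve $G$ of theorem \ref{nonlc} does occur. Let $k(u)$ be a polynomial with simple non-zero roots, and let ${\cal C} \rightarrow \Delta$ be the family of projective curves $y^2=(x^3-t)k(x^3)$. Its total space is smooth, and the only singular point of the special fiber is a cusp. The group $\ZZ/6\ZZ$ acts on ${\cal C}$ by $(x,y) \mapsto (e^{2\pi i/3}x,-y)$ and on an elliptic curve $A$ by translations. Put $X=({\cal C} \times A)/(\ZZ/6\ZZ)$.

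The vanishing cycles form a local system with fiber $\ZZ^2$ on the elliptic curve $G=A/(\ZZ/6\ZZ)$. An element $\gamma$ of the abelian group $\pi_1(G)$ acts with characteristic polynomial $s^2-s+1$. Thus $\gamma-1$ is invertible over $\ZZ$ and the local system has no cohomology. So $X \rightarrow \Delta$ is a singular homology fiber bundle, with $\alpha=5/6$. Its fibers have Kodaira dimension $0$ if $k$ is constant and $1$ otherwise.}
\end{exam}

\begin{rem} {\rm The numerical conditions found in section 4 can be satisfied by a non-projective surface. Take two nodal anticanonical curves on a del Pezzo surface of degree one and blow up a general point of one of them. Glue the two curves so that their nodes and their common point become one triple point, with the dunce hat as dual complex (cf. \cite{rollenske}, \cite{soukhanov}). Here $n=1$, $m_C=3$, and $e=\pm(C^+-C^-)$ is the class of the exceptional curve. This curve is homologous to zero on the glued surface. So the ample class at the end of the proof of theorem \ref{lc} is essential to the argument.}
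\end{rem}

\begin{rem} {\rm Section 3 uses only that $X_0$ is reduced and that the vanishing cohomology has no part with eigenvalue $\exp(-2\pi i\alpha)$. Apart from the reducedness of $X_0$, integer coefficients are needed only in section 4.}
\end{rem}

\begin{thebibliography}{99}

\bibitem{acampo1} N. A'Campo, Le nombre de Lefschetz d'une monodromie, Indag. Math. 35 (1973), 113--118.

\bibitem{acampo2} N. A'Campo, La fonction z\^eta d'une monodromie, Comment. Math. Helv. 50 (1975), 233--248.

\bibitem{BS} N. Budur, M. Saito, Multiplier ideals, $V$-filtration, and spectrum, J. Algebraic Geom. 14 (2005), 269--282.

\bibitem{CK} M. Corr\^ea, J. Koll\'ar, Homology fiber bundles of varieties, that are not topological fiber bundles, preprint.

\bibitem{CKSW} M. Corr\^ea, J. Koll\'ar, S. Schreieder, B. Wang, Invisible singularities in complex algebraic geometry, arXiv:2608.10973.

\bibitem{BK} J. Fern\'andez de Bobadilla, J. Koll\'ar, Homotopically trivial deformations, J. Singul. 5 (2012), 85--93.

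\bibitem{HS} F. Hao, S. Schreieder, Holomorphic one-forms without zeros on threefolds, Geom. Topol. 25 (2021), 409--444.

\bibitem{kollar} J. Koll\'ar, Singularities of the minimal model program, Cambridge Tracts in Math. 200, 2013.

\bibitem{KM} J. Koll\'ar, S. Mori, Birational geometry of algebraic varieties, Cambridge Tracts in Math. 134, 1998.

\bibitem{KP} J. Koll\'ar, J. Pardon, Algebraic varieties with semialgebraic universal cover, J. Topol. 5 (2012), 199--212.

\bibitem{LR} W. Liu, S. Rollenske, Two-dimensional semi-log-canonical hypersurfaces, Le Matematiche 67 (2012), 185--202.

\bibitem{milnor} J. Milnor, Singular points of complex hypersurfaces, Ann. of Math. Studies 61, 1968.

\bibitem{mori} S. Mori, Threefolds whose canonical bundles are not numerically effective, Ann. of Math. 116 (1982), 133--176.

\bibitem{olano} S. Olano, Weighted multiplier ideals of reduced divisors, Math. Ann. 384 (2022).

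\bibitem{rollenske} S. Rollenske, A new irreducible component of the moduli space of stable Godeaux surfaces, Manuscripta Math. 149 (2016), 117--130.

\bibitem{saito1} M. Saito, Modules de Hodge polarisables, Publ. RIMS 24 (1988), 849--995.

\bibitem{saito2} M. Saito, Mixed Hodge modules, Publ. RIMS 26 (1990), 221--333.

\bibitem{SY} C. Schnell, R. Yang, Higher multiplier ideals, arXiv:2309.16763.

\bibitem{soukhanov} L. Soukhanov, Non-collapsible dual complexes and fake del Pezzo surfaces, preprint, 2019.

\bibitem{steenbrink} J. Steenbrink, Mixed Hodge structure on the vanishing cohomology, Real and complex singularities (Oslo 1976), Sijthoff and Noordhoff, 1977, 525--563.

\bibitem{zucker} S. Zucker, Hodge theory with degenerating coefficients: $L_2$ cohomology in the Poincar\'e metric, Ann. of Math. 109 (1979), 415--476.

\end{thebibliography}

\end{document}
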